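\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[title]{appendix}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Symplectic Minimal Surfaces in a K\"ahler--Einstein Surface
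of Negative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the homological existence problem for immersed symplectic minimal
surfaces in a compact K\"ahler--Einstein surface of negative scalar curvature.
Every integral class of positive symplectic area contains infinitely many
closed connected symplectic minimal surfaces that are not holomorphic.
This is a homological form of a conjecture of Tian.
The surfaces are nondegenerate, so they persist as critical points of the
functional $L_\beta$ for small $\beta>0$.
\end{abstract}

\section{Introduction}

Let $(M,\omega,J)$ be a compact connected K\"ahler surface with metric
$\bar g$. An immersion $F:\Sigma\to M$ of a closed oriented surface has a
K\"ahler angle $\alpha$, determined by $F^*\omega=\cos\alpha\,d\mu$
\cite{CW}. We call $F$ symplectic when $\cos\alpha$ is positive.
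Holomorphic curves, for which $\cos\alpha\equiv1$, are the basic examples of
symplectic minimal surfaces. They occur only in effective classes, whereas
the only evident restriction on the class $A$ of a symplectic surface is
$\omega(A)>0$.

Tian~\cite{Tian} conjectured that an embedded symplectic surface in a
K\"ahler--Einstein surface is isotopic, in a suitable sense, to a symplectic
minimal surface. This existence problem motivates the symplectic mean
curvature flow of Chen and Li~\cite{CL} and M.-T.~Wang~\cite{Wang}.
Symplectic minimal surfaces are also the starting points of the continuity
method of Han, Li, and Sun~\cite{HLS} for the functionals
\[
L_\beta(\Sigma)=\int_\Sigma\cos^{-\beta}\alpha\,d\mu,\qquad\beta\geq0,
\]
whose critical points are called $\beta$-symplectic critical surfaces.
W.~Wang~\cite{WW} recently excluded Type~I singularities for the gradient
flow of $L_\beta$. These results do not decide which classes contain a
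stationary surface.

When the Einstein constant is positive, Wolfson's theorem~\cite{W} says that
symplectic minimal surfaces are holomorphic. When it is negative,
Arezzo~\cite{Arezzo} found nonholomorphic symplectic minimal spheres in
certain surfaces. In a product of hyperbolic curves, the minimal graphs of
Schoen~\cite{Schoen} give further examples, and Loftin and
McIntosh~\cite{LM} described the equivariant minimal surfaces in the complex
hyperbolic plane. All of these constructions use special features of the
ambient surface. We show that in negative scalar curvature the condition
$\omega(A)>0$ is always sufficient.

\begin{theorem}\label{thm:main}
Let $M$ be a compact K\"ahler--Einstein surface of negative scalar curvature,
and let $A\in H_2(M;\mathbb Z)$ satisfy $\omega(A)>0$. Then there are minimal
immersions $F_j:\Sigma_j\to M$, $j\geq1$, of closed connected oriented
surfaces with the following properties.
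\begin{enumerate}
\item[(i)] Each $F_j$ is symplectic and represents $A$.
\item[(ii)] Each $F_j$ has nonconstant K\"ahler angle, and hence is not
holomorphic. Its Jacobi operator is invertible.
\item[(iii)] As $j\to\infty$, the maximum of the second fundamental form tends
to infinity and the images converge to $M$ in the Hausdorff distance.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
A compact K\"ahler--Einstein surface contains a closed connected symplectic
minimal surface of nonconstant K\"ahler angle if and only if its scalar
curvature is negative. In that case, for each class $A$ with $\omega(A)>0$
there is $\beta_0>0$ such that $A$ contains a nonholomorphic
$\beta$-symplectic critical surface for every $\beta\in[0,\beta_0)$.
\end{corollary}

The class $A$ need not be of type $(1,1)$, and we do not pass to a multiple
of it. On the other hand, our surfaces are immersed and have very large
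genus. We prove nothing about a prescribed isotopy class, so
Theorem~\ref{thm:main} is the homological form of Tian's conjecture and not
the conjecture itself.

The surfaces are nearly Lagrangian outside finitely many discs, each of which
contains one complex point. The construction borrows several ideas. We use
the twistor description of minimal surfaces~\cite{ES,W}, the second variation
formula of Micallef and Wolfson~\cite{MW}, and formal flat connections in the
manner of K.-T.~Chen~\cite{Chen}. Pieces are matched by Hall's marriage
theorem, as in Lax~\cite{Lax} and in Kahn and Markovic~\cite{KM}.
Resonances are avoided by varying a scale parameter, as in Malchiodi and
Montenegro~\cite{MM}.

Section~\ref{sec:bulk} constructs a family of formal minimal Lagrangian
surfaces with an invariant measure. Section~\ref{sec:disc} constructs a formal
minimal disc asymptotic to this family, and Section~\ref{sec:gap} gives a
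spectral gap for its Jacobi operator. In Section~\ref{sec:closing} we join
copies of the disc into a closed surface in the class $A$, and in
Section~\ref{sec:existence} we perturb it to a minimal surface.
The identities for the Gauss section and the Jacobi operator are derived in
Appendix~\ref{app}.

\section{A formal family of minimal Lagrangian surfaces}\label{sec:bulk}

From now on $\Ric=-\lambda\bar g$ with $\lambda>0$. We write $K$ for the
canonical bundle and set
\[
Z:=c_1(K)(A)=\frac{\lambda}{2\pi}\,\omega(A),
\]
a positive integer. The word \emph{formal} refers to power series in a
parameter $\e$, which will be the length scale of our surfaces.

On $\C^2$, let $\Omega=i\,dz^1\wedge dz^2$, and define
\[
\sigma(u_1,u_2)=(-\bar u_2,\bar u_1),\qquad
T_wu=u+\sigma(wu)\quad(w\in\C),\qquad I=T_1JT_1^{-1}.
\]
Each $T_w$ is conformal, and $I$ is the orthogonal complex structure with
K\"ahler form $\re\Omega$. Both $\omega$ and $\im\Omega$ vanish on
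$I$-complex lines.

Let $\pi:P\to M$ be the unitary frame bundle. It is a closed connected
$8$-manifold, and we normalize its natural volume to be one.
For $u\in\C^2$, the standard horizontal vector field $E(u)$ is divergence
free. A frame $p$ carries $\Omega$ to a unit element $\Omega_p\in K$, so we
may regard $\omega$ and $\Omega$ as forms on $P$. Define the real one-form
$a$ on $P$ by $\nabla\Omega=-ia\,\Omega$. Then
\begin{equation}\label{eq:structure}
da=\lambda\omega,\qquad d\im\Omega=-a\wedge\re\Omega .
\end{equation}

We first fix the Riemann surface on which the construction is modelled.

\begin{lemma}\label{lem:base}
There are a closed hyperbolic Riemann surface $S$, a pair
$\varphi=(\varphi_1,\varphi_2)$ of holomorphic one-forms, and a simple closed
geodesic $\Gamma$ dividing $S$ into a part $X$ of genus at least two and a
part $Y$ of genus seven, such that:
\begin{enumerate}
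\item[(i)] $\varphi_1$ and $\varphi_2$ are $L^2$-orthogonal, have equal norms,
and have no common zero;
\item[(ii)] near $Y$, the closed form $\theta:=T_1\varphi$ has a primitive
$f$, and $\omega(f,df)$ is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a curve $C$ of genus two and an orthonormal basis $\varphi$ of its
holomorphic one-forms. Then (i) holds on every finite cover of $C$.
The form $\theta$ maps tangent planes to $I$-complex lines. Hence, on the
universal cover, $\theta=df$ and $\omega(f,df)=dq$ for some $f$ and $q$.
Deck transformations act on $(f,q)$ through the Heisenberg group.
Let $\hat C$ be the cover defined by the kernel of this action. Its deck
group is infinite, finitely generated and nilpotent. It therefore has
polynomial growth and is residually finite.

By polynomial growth, $\hat C$ contains connected unions of $n$ fundamental
polygons with $o(n)$ unglued sides, for a sequence $n\to\infty$. Such a union
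has Euler characteristic $-2n+o(n)$ and $o(n)$ boundary circles, so its genus
tends to infinity. Choose a subsurface $Y\subset\hat C$ of genus seven with
one boundary circle. By residual finiteness, it embeds in finite covers $S$
of $C$ of arbitrarily large degree. Condition (ii) is invariant under
isotopy, so we may make $\partial Y$ geodesic.
\end{proof}

A connection on $S\times P\to S$ is a one-form $\cA$ on $S$ with values in the
vector fields on $P$. A section $p$ is parallel if $dp=\cA(p)$, and the
curvature is $d\cA+\frac12[\cA,\cA]$. If $\Xi$ is a function on $S$ with values
in vector fields, the gauge transformation $p\mapsto\exp(\Xi)p$ changes $\cA$
by $d\Xi+[\cA,\Xi]$ to first order in $\Xi$. For a two-form $\phi$ on $P$, we
write $\phi(\cA,\cA)$ for the two-form
$(v_1,v_2)\mapsto\phi(\cA(v_1),\cA(v_2))$ on $S$. It depends on a point of $P$.

\begin{proposition}\label{prop:bulk}
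There are formal flat connections $\cA$ and $\cA'$, related by a formal gauge
transformation equal to the identity at $\e=0$, with the following properties.
\begin{enumerate}
\item[(i)] $\cA$ takes values in divergence free vector fields and vanishes
near $Y$. For every harmonic two-form $\phi$ on $M$, we have
$\int_S\int_P\phi(\cA,\cA)=0$.
\item[(ii)] $\cA'=\e E(\theta)+\e^2\cA_2'+\cdots$ with $\cA_2'$ vertical, and
\[
a(\cA')=0,\qquad\omega(\cA',\cA')=0,\qquad\im\Omega(\cA',\cA')=0 .
\]
\end{enumerate}
\end{proposition}

By (ii), a parallel section $p$ of $\cA'$ projects to a formal Lagrangian
surface whose Gauss section is the parallel section $\Omega_p$.
Such a surface is minimal by Lemma~\ref{lem:gauss}.

\begin{proof}
Choose an orthonormal real basis $b_1,\dots,b_4$ of $\C^2$ with $b_2=Ib_1$ and
$b_4=Ib_3$. Write $E_i=E(b_i)$ and $\theta=\sum\theta^ib_i$.
By Lemma~\ref{lem:base}(i), there is $c>0$ with
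\begin{equation}\label{eq:periods}
\int_S\theta^i\wedge\theta^j=c\,\re\Omega(b_i,b_j).
\end{equation}
In particular, the classes $[\theta^i]$ are independent. They vanish on $Y$,
so there are closed forms $\vartheta_j$ supported in the interior of $X$ with
$\int_S\theta^i\wedge\vartheta_j=\delta^i_j$.

\step{Step 1. A divergence free flat connection.}
For a closed two-form $\phi$, the pairing $\int_P\phi(\Xi_1,\Xi_2)$ is a
cocycle on the Lie algebra of divergence free fields (the Lichnerowicz
cocycle). We work in the central extension defined by a basis of the harmonic
two-forms on $M$. In this extension,
\begin{equation}\label{eq:relation}
[E_1,E_2]+[E_3,E_4]=0 .
\end{equation}
Indeed, the vector field on the left is the curvature of $M$ evaluated on the
bivector dual to $\re\Omega$, which vanishes because the curvature has type
$(1,1)$. The central part vanishes because $\re\Omega_p$ has mean zero over
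each fiber.

Let $\fg_1$ be the span of the $E_i$, and set $\fg_{k+1}=[\fg_1,\fg_k]$.
These spaces are finite dimensional, and $[\fg_j,\fg_k]\subset\fg_{j+k}$.
Elements of $\fg_2$ are vertical, and $a([E(u),E(v)])=-\lambda\omega(u,v)$ is
constant on $P$. By \eqref{eq:structure}, it follows that $a$ vanishes on
$\fg_3$. Fix $\xi\in\fg_2$ with $a(\xi)=1$.

Near $Y$, let $\cA^Y=\sum\e^k\cA_k^Y$ be the transform of the zero connection
by $\exp(\e E(f)+\e^2q\xi)$, where $dq=\frac\lambda2\omega(df,f)$. Then
$\cA_1^Y=E(\theta)$ and $a(\cA^Y_2)=0$. We extend $\cA^Y$ to a flat connection
$\cA''=\sum\e^k\cA_k''$ on $S$, with $\cA''_k$ valued in $\fg_k$,
$\cA_1''=E(\theta)$ and $a(\cA_2'')=0$. Flatness at order $k$ reads
\[
d\cA''_k=-o_k,\qquad o_k:=\tfrac12\sum_{i+j=k}[\cA''_i,\cA''_j].
\]
Since $X$ is connected, a solution equal to $\cA_k^Y$ near $Y$ exists if
$\int_So_k=0$.

For $k=2$, this integral vanishes by \eqref{eq:periods} and
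\eqref{eq:relation}. Moreover $a(o_2)=0$, so we can solve with
$a(\cA_2'')=0$. For $k\geq3$, write $\int_So_k=\sum_i[E_i,\Xi_i]$ with
$\Xi_i\in\fg_{k-1}$. When $k=3$, we take $\Xi_i=\int_S\theta^i\wedge\cA_2''$,
so that $a(\Xi_i)=0$. Subtracting $\sum\vartheta_i\Xi_i$ from $\cA''_{k-1}$
preserves the earlier equations and makes $\int_So_k$ vanish. This completes
the induction.

Extend $f$ and $q$ smoothly to $S$, and let $\cA$ be the transform of $\cA''$
by the inverse of $\exp(\e E(f)+\e^2q\xi)$. It vanishes near $Y$. The central
part of its flatness equation says that $\int_P\phi(\cA,\cA)$ is exact on $S$.
This proves (i). We now forget the central parts.

\step{Step 2. Correction of the errors.}
Start with $\cA'=\cA''$. Both $a(\cA')$ and $\im\Omega(\cA',\cA')$ are
$O(\e^4)$. Suppose that they are $O(\e^k)$, where $k\geq4$, with coefficients
$e_1$ and $e_2$ at order $k$. We remove these coefficients by two gauge
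transformations, each of which changes $\cA'$ by $O(\e^{k-1})$.

For $u\in C^\infty(P)$, let $\nabla u=\sum(E_iu)b_i$ and
$\Xi_u=u\xi+\lambda^{-1}E(J\nabla u)$. By \eqref{eq:structure} and Cartan's
formula, the Lie derivative $\cL_{\Xi_u}a$ vanishes on horizontal vectors.
Since $\im\Omega(Jv,\cdot)=\re\Omega(v,\cdot)$, we also have
\[
(\cL_{\Xi_u}\im\Omega)(E_1,E_2)=\lambda^{-1}(E_1^2+E_2^2)u-u,
\]
and likewise for $(E_3,E_4)$. Thus the gauge transformation
$\exp(\e^{k-2}\Xi_u)$ keeps both errors of order $\e^k$. By
\eqref{eq:periods}, it changes the function $\int_Se_2$ on $P$ by
$c\lambda^{-1}(\sum E_i^2-2\lambda)u$. The operator $2\lambda-\sum E_i^2$
commutes with the Laplacian of $P$ and is at least $2\lambda$ on each of its
eigenspaces. It is therefore invertible on $C^\infty(P)$, and we can arrange
that $\int_Se_2=0$.

Next give $S$ the metric $|\theta|^2$. Let $u$ be a function and $v$ a vector
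field on $S$, both depending on a point of $P$. The gauge transformation
$\exp(\e^{k-1}E(J\theta(v))+\e^ku\xi)$ replaces the errors by
\[
e_1+du-\lambda v^\flat,\qquad e_2+d{*}v^\flat .
\]
Both vanish if $\lambda v^\flat=e_1+du$ and $d{*}du=-\lambda e_2-d{*}e_1$.
The last equation is solvable because $\int_Se_2=0$.

By induction, both errors vanish to all orders. Finally, flatness and
$a(\cA')=0$ give $da(\cA',\cA')=0$, which is the equation for $\omega$.
\end{proof}

\section{A formal minimal disc with one complex point}\label{sec:disc}

We construct a formal minimal disc that approaches the surfaces of
Proposition~\ref{prop:bulk} at infinity. Identify the universal cover of $S$
with the unit disc $\D$, so that the origin lies over a zero of $\varphi_2$.
Let $r$ be the hyperbolic distance from the origin, and let
$B_t=\{r\leq t\}$. Norms on $\D$ are hyperbolic unless stated otherwise.

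\begin{definition}
A smooth tensor on $\D$ is \emph{tame} if it and all its covariant derivatives
are $O(e^{\gamma r})$ for every $\gamma>0$. It is \emph{decaying} if they are
$O(e^{-\gamma r})$ for every $\gamma<1$. A formal series has either property
if all its coefficients do.
\end{definition}

The product of a tame tensor and a decaying tensor is decaying. The function
$\rho=1-|z|^2$ and the form $dz$ are decaying.

The leading term of the disc is the map $F_0:\D\to\C^2$ with $F_0(0)=0$ and
\begin{equation}\label{eq:flat}
dF_0=T_z(\psi\,dz),\qquad\psi\,dz:=(\varphi_1,\varphi_2/z).
\end{equation}
The right-hand side is closed because $\psi$ is holomorphic. By
Lemma~\ref{lem:gauss}, $F_0$ is a conformal minimal immersion with Gauss
section $z\Omega$. Its induced metric is uniformly equivalent to the
hyperbolic metric. Let $f=(f_1,f_2)$ now denote the primitive of $\theta$ on
$\D$ with $f(0)=0$, and let $U_\tau=\operatorname{diag}(1,\bar\tau)$. Then
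\[
y_0:=F_0-U_zf\qquad\text{satisfies}\qquad
dy_0=\bigl(0,\ \rho\,\varphi_2/z-f_2\,d\bar z\bigr),
\]
so $dy_0$ is decaying. Thus $F_0$ is asymptotic, in the direction
$\tau\in S^1$, to a unitary image of $f$.

Let $\dot F$ be a variation of $F_0$. Denote by $\dot w$ and $\dot\mu$ the
resulting variations of the Gauss section and of the Beltrami coefficient of
the induced metric. A nearby immersion has differential
$T_w(\tilde\psi\,(dz+\mu\,d\bar z))$. Differentiating this expression gives
\begin{equation}\label{eq:variation}
\bigl(T_z^{-1}d\dot F\bigr)^{0,1}
=\Bigl(\dot\mu\,\psi+\frac{\overline{\dot w}}{1+|z|^2}\,\sigma\psi\Bigr)d\bar z .
\end{equation}
The vectors $\psi$ and $\sigma\psi$ form an orthogonal basis of $\C^2$.
Hence prescribing the left-hand side is equivalent to prescribing
$(\dot w,\dot\mu)$, and one is decaying exactly when the other is.

\begin{lemma}\label{lem:dbar}
\begin{enumerate}
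\item[(i)] For a decaying $(0,1)$-form $e$, there is a bounded function
$\dot\tau$ with $\bar\partial\dot\tau=e$ such that $d\dot\tau$ and
$\re(\bar z\dot\tau)$ are decaying.
\item[(ii)] For a decaying $\C^2$-valued $(0,1)$-form $e$, there is a bounded
map $\dot y$ with $(T_z^{-1}d\dot y)^{0,1}=e$ such that $d\dot y$ is decaying.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Euclidean coefficient of $e$ lies in $L^p$ for all $p<\infty$. Its
Cauchy transform $u$ is therefore H\"older continuous on $\C$ with every
exponent $\gamma<1$, and is holomorphic outside $\overline\D$. Set
$\dot\tau(z)=u(z)-z^2\overline{u(1/\bar z)}$. Then $\bar\partial\dot\tau=e$,
and $\re(\bar z\dot\tau)=0$ on $|z|=1$. The oscillation of $\dot\tau$ on a
hyperbolic unit ball is $O(\rho^\gamma)$, so interior estimates give the
result.

(ii) For $0<\gamma<1$, the hyperbolic Laplacian satisfies
$\Delta\rho^\gamma\leq-\gamma(1-\gamma)\rho^\gamma$. Using these barriers,
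Poisson's equation with decaying data has a decaying solution. The form
$T_z(\partial u+e)$ is closed precisely when
\[
\bar\partial\partial u=-de-T_z^{-1}\sigma(dz\wedge e).
\]
Take a decaying solution $u$, and let $\dot y$ be a primitive of this form.
\end{proof}

Fix a frame at a point $x_0\in M$. We use the coordinates
$y\mapsto\exp_{x_0}(\e y)$ and the rescaled metric $\e^{-2}\bar g$, and we
trivialize $P$ and $K$ by radial parallel transport. The metric, the complex
structure and the connection are then Euclidean up to $O(\e^2)$, with Taylor
coefficients polynomial in $y$. At a point $(y,U)\in\C^2\times U(2)$,
Proposition~\ref{prop:bulk}(ii) gives
$\cA'=(U\theta)\cdot\partial_y+O(\e^2)$.

For $|\tau|=1$, let $\Phi(z;y,\tau)$ be the formal parallel section of $\cA'$
over $\D$ with value $(y,U_\tau)$ at the origin. Its projection $G$ and its
Gauss section $\varpi=\Omega_\Phi$ have the form
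\begin{equation}\label{eq:leaves}
G(z;y,\tau)=y+U_\tau f(z)+O(\e^2),\qquad\varpi(z;y,\tau)=\tau+O(\e^2).
\end{equation}
The coefficients are iterated integrals of bounded forms along geodesics.
They are polynomial in $y$, smooth in $\tau$, and tame in $z$. We extend $G$
and $\varpi$ to all $\tau\in\C$ by keeping the leading terms in
\eqref{eq:leaves} and extending the higher coefficients by a radial cutoff.

A pair of formal series $y=y_0+O(\e^2)$, $\tau=z+O(\e^2)$ on $\D$ is
\emph{admissible} if its coefficients are bounded and $dy$, $d\tau$,
$1-|\tau|^2$ are decaying. To such a pair we associate
\begin{equation}\label{eq:ansatz}
F(z)=G(z;y(z),\tau(z))=F_0+O(\e^2),\qquad
w(z)=\varpi(z;y(z),\tau(z))=z+O(\e^2).
\end{equation}

\begin{proposition}\label{prop:disc}
There is an admissible pair for which $F$ is formally minimal with Gauss
section $w$. The series $F$ is tame, and $\nabla w$ and $\cos\alpha$ are
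decaying.
\end{proposition}

\begin{proof}
Let $w_F$ be the Gauss section of $F$, and let $\mu_F$ be the Beltrami
coefficient of its induced metric. By Lemma~\ref{lem:gauss}, we must solve
\[
\cE_1:=w-w_F=0,\qquad
\cE_2:=(\nabla_{\bar z}w-\mu_F\nabla_zw)\,d\bar z=0 .
\]
The quantities $\cE_1$, $\nabla w$ and $1-|w|^2$ at a point depend only on the
one-jet of $(y,\tau)$ there. By Proposition~\ref{prop:bulk}(ii), they vanish if
$(\tau,dy,d\tau)$ is replaced by $(\tau/|\tau|,0,0)$. For an admissible pair,
this replacement is a decaying change on $\{r\geq1\}$. Hence these quantities
are decaying, and so is $\cE_2$, \emph{for every admissible pair}.

For the pair $(y_0,z)$, both errors are $O(\e^2)$. Suppose that an admissible
pair has errors $O(\e^k)$, where $k\geq2$, with coefficients $e_1$ and $e_2$.
Adding $\e^k(\dot y,\dot\tau)$ to the pair changes $F$ at order $k$ by
$\dot F=\dot y+(0,\overline{\dot\tau}f_2)$. The coefficients of the errors
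become
\begin{equation}\label{eq:newerrors}
e_1+\dot\tau-\dot w,\qquad e_2+\bar\partial\dot\tau-\dot\mu\,d\bar z .
\end{equation}

First choose $\dot\tau$ by Lemma~\ref{lem:dbar}(i) with
$\bar\partial\dot\tau=-e_2$, and take $\dot y=0$. To keep the pair admissible,
we replace $\tau$ by
\[
\tau\exp(\e^k\chi\dot\tau/z)+\e^k(1-\chi)\dot\tau
=\tau+\e^k\dot\tau+O(\e^{k+1}),
\]
where $\chi$ vanishes near the origin and equals one on $\{r\geq1\}$. The new
first error is decaying, by admissibility. The new second error is
$-\dot\mu\,d\bar z$, and we claim that $\dot\mu$ itself is decaying. Indeed,
modulo decaying terms $d\dot F=(0,\overline{\dot\tau}\,df_2)$ is an
infinitesimal unitary rotation of $dF_0$, because $\re(\bar z\dot\tau)$ is
decaying. A rotation does not change the induced metric.

By \eqref{eq:variation} and Lemma~\ref{lem:dbar}(ii), we can now choose
$\dot y$ to make arbitrary decaying changes in $\dot w$ and $\dot\mu$. In
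particular, we can make both expressions in \eqref{eq:newerrors} vanish.
The proposition follows by induction.
\end{proof}

The next lemma is the nondegeneracy needed in Section~\ref{sec:gap}.

\begin{lemma}\label{lem:nojacobi}
The immersion $F_0$ has no nonzero normal Jacobi field in $L^2$.
\end{lemma}

\begin{proof}
Let $s$ be such a field. By elliptic estimates, all its derivatives lie in
$L^2$. Hence the corresponding functions $\dot w$ and $\dot\mu$ lie in
$W^{1,2}$. By Lemma~\ref{lem:gauss}, the Jacobi equation is
$\partial_{\bar z}\dot w=\dot\mu$.

For $u\in C_c^\infty(\D)$ and a real weight $\chi$, integration by parts gives
\[
\int|u_{\bar z}|^2e^\chi\,dx\,dy\geq\int\chi_{z\bar z}|u|^2e^\chi\,dx\,dy .
\]
Take $\chi=-2\log(b-|z|^2)$ with $b>1$. By density the inequality applies to
$u=\dot w$, and letting $b\downarrow1$ gives
\[
2\int|\dot w|^2\rho^{-4}\,dx\,dy\leq\int|\dot\mu|^2\rho^{-2}\,dx\,dy<\infty .
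\]
Thus the real vector field $v$ with $dz(v)=-\dot w$ lies in $L^2$, and so does
$\dot F:=s+dF_0(v)$.

Adding $dF_0(v)$ changes $\dot w$ by $dz(v)$ and $\dot\mu$ by
$\partial_{\bar z}(dz(v))$. Both variations therefore vanish for $\dot F$.
By \eqref{eq:variation}, $d\dot F=T_z\vartheta$ with $\vartheta$ of type
$(1,0)$. Since $d\dot F$ is closed, $\vartheta$ is holomorphic, and $\dot F$ is
harmonic. The circular means of $|\dot F|^2$ are nondecreasing and
$\int|\dot F|^2\rho^{-2}\,dx\,dy<\infty$. Hence $\dot F=0$, and $s=0$.
\end{proof}

\section{A spectral gap for the Jacobi operator}\label{sec:gap}

We show that, for suitable $\e$, the Dirichlet spectrum of a large piece of
the disc stays a power of $\e$ away from zero. All geometric quantities in
this section refer to the metric $\e^{-2}\bar g$. We set $m=\lambda\e^2$.

Fix a large integer $N$, and let $F_\e$ be the series of
Proposition~\ref{prop:disc} truncated after order $N$. From now on, a bound
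$O(\cdot)$ for a tensor includes its derivatives up to order six. Constants
may depend on $N$ but not on $\e$, and $\e$ is small.

Let $L$ be the Jacobi operator and $D$ the Cauchy--Riemann operator of the
normal bundle, as in Appendix~\ref{app}. Define operators of order zero by
\begin{equation}\label{eq:VW}
L=D^*D+m+V,\qquad DD^*=\nabla^*\nabla+W .
\end{equation}
By Lemma~\ref{lem:jacobi} and Proposition~\ref{prop:disc}, the formal
expansions of $V$ and $W$ are decaying. Consider a ball of radius
$C\log(1/\e)$, with $C$ fixed. There tame coefficients are $O(\e^{-\gamma})$
for every $\gamma>0$. Hence $F_\e$ is an immersion of uniformly bounded
geometry on this ball, its differential is $dF_0+O(\e)$, and
\begin{equation}\label{eq:discbounds}
\HH=O(\e^N),\qquad V,\,W=O(e^{-r/2}+\e^N).
\end{equation}

The induced metrics are equivalent to the hyperbolic metric with a constant
independent of $N$. By Kato's inequality, compactly supported sections
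satisfy $\|u\|\leq C_0\|\nabla u\|$, where $C_0$ is independent of $N$ and
$\|\cdot\|$ is the $L^2$ norm. Choose $\kappa\in(0,1/4)$, independent of $N$, so
that $C_0\kappa|\nabla r|\leq1/2$. We now fix
\[
N\geq\max\{40/\kappa+2,\ 1000\}.
\]
For small $\e_0$, we consider $\e\in[\e_0,2\e_0]$ and set
\[
R=40\kappa^{-1}\log(1/\e_0),\qquad r_0=4\log(1/\e_0)+C .
\]
On $B_R$ we have $V,W=O(e^{-r/2})$. We choose the constant in $r_0$ so that
$|V|\leq m/4$ on $B_R\setminus B_{r_0}$. The area of $B_{r_0}$ is at most
$C\e^{-4}$.

\begin{lemma}\label{lem:decay}
Suppose that $Ls=\zeta s$ on $B_R$, with $|\zeta|\leq m/2$ and
$\|s\|_{L^2(B_R)}\leq1$. No boundary condition is assumed. Then
\[
\|e^{\kappa r}Ds\|_{L^2(B_{R/2})}\leq C,\qquad
\|s\|_{W^{1,2}(\{|r-R/2|\leq1\})}\leq C\e^{18}.
\]
\end{lemma}

\begin{proof}
Interior estimates bound $s$ in $W^{1,2}(B_{R-1})$. By \eqref{eq:VW}, the
section $u=Ds$ satisfies
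\[
(\nabla^*\nabla+m-\zeta)u=-Wu-D(Vs).
\]
Let $\chi$ be the product of $e^{\kappa\min\{r,R-r\}}$ and a cutoff that passes
from one to zero on $R-2\leq r\leq R-1$. The right-hand side above, multiplied
by $\chi$, is bounded in $L^2$. Testing with $\chi^2u$ and using
$m-\zeta\geq0$, we obtain
\[
\|\nabla(\chi u)\|^2\leq\bigl\||\nabla\chi|u\bigr\|^2+C\|\chi u\|
\leq(2C_0)^{-2}\|\chi u\|^2+C+C\|\chi u\|.
\]
Thus $\|\chi u\|_{W^{1,2}}\leq C$, which gives the first estimate. On
$\{|r-R/2|\leq2\}$ we have $\chi\geq c\e^{-20}$ and $|V|\leq C\e^{20}$. The
identity $(m-\zeta)s=-D^*u-Vs$ bounds the $L^2$ norm of $s$ there by
$C\e^{18}$. An interior estimate completes the proof.
\end{proof}

\begin{proposition}\label{prop:gap}
For every small $\e_0$, there is $\e\in[\e_0,2\e_0]$ such that $L$ has no
Dirichlet eigenvalue on $B_R$ in $[-\e_0^9,\e_0^9]$.
\end{proposition}

\begin{proof}
\step{Step 1. The number of small eigenvalues.}
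Let $s$ lie in the span of the eigenfunctions with eigenvalue at most $m/2$.
By \eqref{eq:VW},
\begin{equation}\label{eq:mass}
\tfrac m2\|s\|^2\geq\langle Ls,s\rangle
\geq\tfrac{3m}4\|s\|^2-C\|s\|^2_{L^2(B_{r_0})}.
\end{equation}
The eigenvalues are bounded below, so $\|Ls\|\leq C\|s\|$, and hence
$|s|\leq C\|s\|$ on $B_{r_0}$. For an orthonormal basis $(s_j)$ of the span,
this gives $\sum|s_j|^2\leq C$ on $B_{r_0}$. Summing \eqref{eq:mass} over the
basis, we find that the span has dimension at most $C\e_0^{-6}$.

\step{Step 2. Small eigenvalues increase with $\e$.}
Identify the normal and tangent bundles of $F_\e$ with those of $F_0$ by
orthogonal projection, normalized so as to be unitary on $L^2$. In this
proof, a prime denotes $\partial/\partial\e$. The series \eqref{eq:ansatz} and
the rescaled metric have no term linear in $\e$. Hence, on $B_R$, the
coefficients of $D'$ are $O(\e e^{\kappa r/4})$, and $V'=O(\e e^{-r/2})$.

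The ordered eigenvalues $\zeta_j(\e)$ are locally Lipschitz. By first order
perturbation theory, for almost every $\e$ there is a unit eigenfunction $s$
with
\[
\zeta_j'=2\lambda\e+2\langle D's,Ds\rangle+\langle V's,s\rangle .
\]
Suppose that $|\zeta_j|\leq m/2$. Since $s$ is bounded in $W^{1,2}(B_R)$,
\begin{equation}\label{eq:derivative}
|\zeta_j'-2\lambda\e|
\leq C\e\bigl(\|e^{\kappa r/4}Ds\|+\|e^{-r/4}s\|^2\bigr).
\end{equation}

We claim that the bracket tends to zero with $\e_0$, uniformly over all such
eigenfunctions. Any sequence of them with $\e_0\to0$ subconverges smoothly on
compact sets to an $L^2$ Jacobi field of $F_0$. The limit is zero by
Lemma~\ref{lem:nojacobi}. This settles the second term. Together with the
first estimate of Lemma~\ref{lem:decay}, it also settles the part of the first
term over $B_{R/2}$.

For the remaining part, let $\chi$ pass from zero to one on
$R/2-1\leq r\leq R/2$. On its support, $m-\zeta_j+V\geq0$. Testing the
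eigenvalue equation with $\chi^2s$ and using Lemma~\ref{lem:decay} gives
\[
\|D(\chi s)\|\leq\bigl\||\nabla\chi|s\bigr\|\leq C\e^{18}.
\]
Since $e^{\kappa R/4}=\e_0^{-10}$, the claim follows. By
\eqref{eq:derivative}, we have $\zeta_j'\geq\lambda\e_0$ almost everywhere on
the set where $|\zeta_j|\leq m/2$.

\step{Step 3. The choice of $\e$.}
By Step~2, the set where $|\zeta_j|\leq\e_0^9$ is an interval of length at most
$2\e_0^8/\lambda$. By Step~1, it is empty for $j>C\e_0^{-6}$. These intervals
have total length at most $C\e_0^2$, so they do not cover $[\e_0,2\e_0]$.
\end{proof}

\section{Closing up in a prescribed homology class}\label{sec:closing}

We now complete $Z$ copies of a disc to a closed surface. Set
\[
\delta=\e^N,\qquad\eta=\delta^{1/12}.
\]
In this section $\cA$ denotes the connection of
Proposition~\ref{prop:bulk}(i), truncated after order $N$. Its parallel
transport preserves volume and is trivial over $Y$. Its curvature is
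$O(\delta)$, and so is $\int_S\int_P\phi(\cA,\cA)$ for harmonic $\phi$.

A section $p$ over part of a cover of $S$ is \emph{$\delta$-parallel} if
$dp-\cA(p)=O(\delta)$. Radial parallel transport from a point gives such a
section on any ball of bounded radius. Conversely, $\delta$-parallel sections
that differ by $O(\delta)$ on overlaps can be joined by a partition of unity.
We use this smoothing without further comment, and also with $\eta$ in place
of $\delta$.

\begin{proposition}\label{prop:closing}
Let $t$ exceed a constant depending only on $S$. Let $p$ be a
$\delta$-parallel section over $B_{2t}\setminus B_{t/2}$, and let $G:B_t\to M$
be a continuous map equal to $\pi p$ on $\partial B_t$. Suppose that $\Omega_p$
has winding number one in $G^*K$ along $\partial B_t$.

Then there are a connected finite cover $\Sigma\to S$, containing $Z$ disjoint
copies of $B_t$, and an $\eta$-parallel section over the complement of these
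discs that continues $p$. The map $\Sigma\to M$ given by $G$ on the discs and
by $\pi p$ elsewhere represents $A$, and its image is $C\e$-dense. The
constants do not depend on $t$ or $G$.
\end{proposition}

We will use Ore's observation that every even permutation of a finite set is
a commutator of two permutations of that set~\cite{Ore}.

Cut $X$ and $Y$ along geodesic arcs orthogonal to $\Gamma$, so that each
becomes a convex polygon. The cut sides come in pairs. A \emph{partial cover}
of $X$ or $Y$ is a finite set of copies of its polygon, some of whose cut
sides are glued according to this pairing. All vertices lie on $\Gamma$, so
a partial cover with no unglued cut side is an unbranched cover.

\begin{lemma}\label{lem:completion}
Suppose that a partial cover carries a $\delta$-parallel section on a region
containing every polygon with an unglued cut side. For all large $n$, it can
be completed to a cover by adding $n$ polygons, so that the section extends
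$\delta$-parallel over them. There is a partition of $P$ into $n$ sets of equal
volume and diameter at most $\delta$, each containing the value at the center
of one new polygon.
\end{lemma}

\begin{proof}
Choose such a partition, and label the new polygons by one point from each
set. Label each old polygon with an unglued side by the value of the section
at its center. Fix a pair of cut sides, and let $\varrho:P\to P$ be parallel
transport across it, from center to center. Let $I_+$ and $I_-$ be the sets of
polygons in which the first, respectively the second, side is unglued. Both
have $n+k$ elements, with $k$ independent of $n$. Call $s'\in I_-$ a neighbor of
$s\in I_+$ if its label lies within $C\delta$ of the image under $\varrho$ of
the label of $s$.

For nonempty $I\subset I_+$, let $E$ be the image under $\varrho$ of the closed
$\delta$-neighborhood of the labels of $I$. Its volume is at least
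$(|I|-k)/n$. If the $\delta$-neighborhood of $E$ is all of $P$, every element of
$I_-$ is a neighbor of $I$. Otherwise, since $P$ is connected, this neighborhood
contains a ball of radius $\delta/2$ disjoint from $E$. It then meets at least
$|I|-k+cn\delta^8\geq|I|$ sets of the partition, and their labels are neighbors
of $I$.

Hall's theorem now matches $I_+$ with $I_-$ by neighbors. Glue accordingly for
each pair of sides, and extend the labels by parallel transport.
\end{proof}

The next lemma will be used to adjust the homology class.

\begin{lemma}\label{lem:gadget}
Let $A_0\in H_2(M;\mathbb Z)$ satisfy $c_1(K)(A_0)=0$, and let $S_2$ be a fixed
closed surface of genus two. There are a cover $\Sigma_0\to S_2$ of degree
$O(\eta^{-2})$ and a map $p_0:\Sigma_0\to P$ with $dp_0=O(\eta)$, such that
$\pi p_0$ represents $A_0$.
\end{lemma}

\begin{proof}
Represent $A_0$ by a map from a connected surface $\Sigma'$ of genus
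$g\geq2$. A $U(2)$-bundle of degree zero over $\Sigma'$ is trivial, so this map
lifts to $P$. A cycle of length $2g-1$ is a commutator. Hence $\Sigma'$ is a
cover of the square torus of degree $2g-1$, totally ramified over the origin
and unramified elsewhere. We may take the lift to be Lipschitz for the
resulting flat metric.

Compose this cover with multiplication by $\lceil1/\eta\rceil$ on the torus,
and remove a disc about the origin. We obtain a cover of a one-holed torus, of
degree $O(\eta^{-2})$, whose boundary circles have degree $1$ or $2g-1$. Each of
them bounds a cover of a second one-holed torus. Attaching these gives a cover
$\Sigma_0$ of $S_2$. Collapsing them gives a map $\Sigma_0\to\Sigma'$ of degree
one, under which unit balls have images of diameter $O(\eta)$. Compose with the
lift and smooth.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
\step{Step 1. Closing the lifts of $\Gamma$ that meet the disc.}
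Let $\ell_1,\dots,\ell_k$ be the lifts of $\Gamma$ that meet $B_{t+1}$. They
have distinct endpoints. High powers of the translations along them therefore
generate a Schottky group $\Lambda$, with a fundamental domain containing
$B_{2t}$. In $\D/\Lambda$, each $\ell_i$ becomes a circle, and we may make these
circles as long as we wish.

Fix $C_1$ larger than the diameters of the two polygons. The
$C_1$-neighborhoods of the circles are disjoint bands outside $B_{3t/2}$.
Indeed, two geodesics that meet $B_{t+1}$ and come close to each other outside
$B_{3t/2}$ stay close for time $t/2-C$. For large $t$, this is impossible for
distinct lifts of $\Gamma$. The connection vanishes along $\Gamma$, and $P$ is
connected. We can thus extend $p|_{B_{3t/2}\setminus B_{t/2}}$ along each
circle by a path of speed at most $\delta$, and then over the band by parallel
transport.

Take the polygons of $\D/\Lambda$ that meet $B_{t+1}$ or one of the circles,
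and make $Z$ copies of this configuration. This gives partial covers of $X$
and of $Y$, and each circle is a complete boundary component of both.

\step{Step 2. Completing the covers.}
Complete the partial cover of $Y$ to a finite cover $Y'$ by
Lemma~\ref{lem:completion}. Each boundary circle of $Y'$ other than the
$\ell_i$ also bounds an annular cover of $X$. Add to the partial cover of $X$
the cyclic chain of polygons along that circle, and extend the section to the
chain by parallel transport. Far out on a band, the $X$-polygons have unglued
cut sides. In each of the $Z$ copies, attach one further polygon along such a
side. None of its sides lies on $\partial Y'$.

Now complete the partial cover of $X$ to $X'$ by adding $n$ polygons. The
number $n$ will be large compared with all previous choices. Glue $Y'$ to
$X'$ along all of $\partial Y'$. The result contains the $Z$ discs and carries a
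$\delta$-parallel section outside them. Discard its closed components. They
contain none of the $n$ new polygons and, thanks to the further polygons, none
of the discs. Call the remaining surface $\Sigma_1$.

The boundary $\partial\Sigma_1$ covers $\Gamma$. Let $I$ be its fiber over a
base point, and let $c$ be its monodromy. The boundary monodromies of $X'$ and
$Y'$ are products of commutators, so $c$ is even. Also, $p(s)$ and $p(cs)$ are
$O(\delta)$ apart for every $s\in I$.

The cycle $p(\partial\Sigma_1)$ is null-homologous in $P$. To see this, note
that it is homologous to $Z$ times the loop $p(\partial B_t)$. This loop is
homotopic to a loop in a fiber along which $\Omega_p$ winds once. A connected
surface representing $A$ has a unitary frame outside $Z$ small discs, with
exactly this winding about each disc. So $Z$ times the loop bounds.

\step{Step 3. Filling the boundary by a cover of $Y$.}
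Fix a smooth triangulation of $P$, and take its $\lceil1/\eta\rceil$-fold
edgewise subdivision. Its simplices have size comparable to $\eta$ and
uniformly controlled shape. For $s\in I$, let $v(s)$ be a vertex with largest
barycentric coordinate at $p(s)$, and set $I_v=\{s:v(s)=v\}$. A \emph{jump} of a
permutation is a step between different sets $I_v$. The jumps of $c$ follow
edges of the subdivision. They start within $O(\delta)$ of the walls between
the regions assigned to the vertices. By the equidistribution in
Lemma~\ref{lem:completion}, each $I_v$ has at least a constant times $n\eta^8$
elements, while $c$ has $O(n\delta/\eta)=O(n\eta^{11})$ jumps.

The jumps of $c$ form a null-homologous simplicial cycle. It bounds a sum of
$O(n\eta^9)$ oriented triangles. Indeed, each edge can be pushed to a bounded
path in the fixed triangulation across $O(\eta^{-2})$ small triangles. In the
fixed complex, a null-homologous cycle has a filling of size linear in its
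length. Since $\eta^9\ll\eta^8$, the sets $I_v$ have room for all the choices
below.

For each triangle $(v_0,v_1,v_2)$, choose a $3$-cycle through
$I_{v_0},I_{v_1},I_{v_2}$. Take these cycles disjoint from each other and from
the endpoints of the jumps of $c$, and let $c_1$ be their product. Then
$c_1^{-1}c$ has equally many jumps in the two directions along each edge. Pair
opposite jumps. If a pair ends at $s\in I_{v'}$ and $s'\in I_v$, choose a
further point $s''\in I_v$ at which no jump ends, and form the cycle
$s\mapsto s''\mapsto s'\mapsto s$. Let $c_2^{-1}$ be the product of these
disjoint cycles. Then $c_2^{-1}c_1^{-1}c$ preserves each $I_v$.

This permutation is even, so it is odd on an even number of the $I_v$. The
corresponding vertices form the boundary modulo $2$ of a set of edges in a
spanning tree. For each of these edges, take a transposition in each of its
two sets $I_v$, with all transpositions disjoint. Let $c_3$ be their product.
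We obtain
\[
c=c_1c_2c_3c_4,
\]
where $c_4$ preserves each $I_v$ and is even on it.

Apply Ore's observation to each $3$-cycle, to each double transposition, and
to each $c_4|_{I_v}$. This writes $c_j=[a_j,b_j]$ for $j\leq4$. Let $a_5$ be a
single cycle through all of $I$ that follows a walk around the spanning tree.
Let $b_5,a_6,b_6,a_7,b_7$ be the identity. Then $c=\prod_{j=1}^7[a_j,b_j]$, so
these permutations define a connected cover of $Y$ with boundary
$\partial\Sigma_1$. They have $O(n\eta^9)$ jumps in all, each of length
$O(\eta)$. Attaching this cover gives a connected closed cover $\Sigma$ of $S$.

Give the sheet indexed by $s$ the constant section $v(s)$. Smooth across the
cuts, and interpolate with the boundary values on a collar. The result is
$\eta$-parallel, since $\cA=0$ over $Y$. Away from a bounded neighborhood of the
sheets where a jump occurs, the section is constant except on the collar.
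There its derivative is $O(\delta)$ along $\Gamma$ and $O(\eta)$ across it.
Hence the area of the section over the attached cover is
\begin{equation}\label{eq:fillarea}
O(n\delta\eta)+O(n\eta^9\cdot\eta^2)=O(n\eta^{11}).
\end{equation}

\step{Step 4. Adjusting the homology class.}
Let $A'$ be the class of the map $\Sigma\to M$ constructed so far. The section
$\Omega_p$ does not vanish outside the discs, so $c_1(K)(A')=Z=c_1(K)(A)$.

Let $\phi$ be a harmonic two-form. Parallel transport preserves volume, so the
$n$ new $X$-polygons are equidistributed up to $O(\delta)$ over every point of
$X$. They contribute
\[
n\int_X\int_P\phi(\cA,\cA)+O(n\delta)=O(n\delta)
\]
to $\phi(A')$. The rest of $\Sigma_1$ contributes an amount independent of $n$.
With \eqref{eq:fillarea}, we get $\phi(A')=O(n\eta^{11})$ for large $n$.
Therefore $A-A'$ is a sum of $O(n\eta^{11})$ classes from a fixed finite
symmetric generating set of $\ker c_1(K)\subset H_2(M;\mathbb Z)$.

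Let $Y_2\subset Y$ be a thin one-holed subsurface of genus two carrying the
last four generators. Over $Y_2$, the cover attached in Step~3 is trivial, and
the section is $v(s)$ on the sheet $s$. Regard $Y_2$ as $S_2$ with a disc
removed. For each summand of $A-A'$, take the pair $(\Sigma_0,p_0)$ of
Lemma~\ref{lem:gadget}, and remove the lifts of this disc. Each boundary
circle has degree one, and $p_0$ maps it within $O(\eta)$ of a vertex $v$.
Remove one sheet $s\in I_v$ of $Y_2$ from $\Sigma$, and glue this circle in its
place, changing $p_0$ by $O(\eta)$ to match the value $v$.

This uses $O(n\eta^{11}\cdot\eta^{-2})=O(n\eta^9)$ sheets, so distinct sheets
are available. Each such operation adds its summand to the homology class. The
new cover is still connected because of $a_5$, and it represents $A$. Its
image is $C\e$-dense because the labels of the new $X$-polygons are
$\delta$-dense in $P$.
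\end{proof}

\section{Existence of symplectic minimal surfaces}\label{sec:existence}

We combine the preceding sections to obtain a closed approximate solution,
and then correct it. Choose $\e$ by Proposition~\ref{prop:gap}, and use the
metric $\e^{-2}\bar g$. Set
\[
t=4N\log(1/\e),\qquad N'=N/12-2>62 .
\]

\begin{lemma}\label{lem:approx}
There is an immersion $F^0:\Sigma\to M$ of a closed connected surface that
represents $A$ and equals $F_\e$ on $Z$ disjoint copies of $B_{t-1}$. It has
uniformly bounded geometry, and $\cos\alpha\geq-1/2$. Moreover,
\begin{equation}\label{eq:approx}
\HH=O(\e^{N'}),\qquad V,\,W=O(e^{-r/2}+\e^{N'}),
\end{equation}
where $r=\infty$ outside the discs. There we also have $\cos\alpha=O(\e^{N'})$.
\end{lemma}

\begin{proof}
For the pair $(y,\tau)$ of Proposition~\ref{prop:disc}, consider the formal
section $\hat\Phi(z)=\Phi(z;y(z),\tau(z)/|\tau(z)|)$ on $\{r\geq1\}$. By
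admissibility, $d\hat\Phi-\cA'(\hat\Phi)$ and $\pi\hat\Phi-F$ are decaying.
Truncate $\hat\Phi$ and $\cA'$ after order $N$, using exponential coordinates
on $U(2)$. For $r\geq t/2$ we have $e^{-r/2}\leq\delta$. Thus, on
$B_{2t}\setminus B_{t/2}$, the section $\hat\Phi$ is $\delta$-parallel for $\cA'$,
and $\pi\hat\Phi-F_\e=O(\delta)$. By \eqref{eq:leaves}, $\Omega_{\hat\Phi}$ is
close to $z/|z|$, so it has winding number one.

Truncating the gauge transformation of Proposition~\ref{prop:bulk} gives a
family $\Psi=\mathrm{id}+O(\e)$ of diffeomorphisms of $P$ that takes $\cA$ to
$\cA'+O(\delta)$. Apply Proposition~\ref{prop:closing} to $p=\Psi^{-1}\hat\Phi$,
with $G$ obtained from $F_\e$ by a small deformation near $\partial B_t$. Put
$p'=\Psi p$. Define $F^0=\pi p'$ outside the discs, and interpolate between
$F_\e$ and $\pi\hat\Phi$ on $t-1\leq r\leq t$. This map is homotopic to the map
of Proposition~\ref{prop:closing}, so it represents $A$.

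Outside the discs, $dp'=\cA'(p')+O(\eta)$. In the frame $p'$ and the rescaled
metric, the differential of $F^0$ is therefore $\theta+O(\e)$. By
Proposition~\ref{prop:bulk}(ii), the pullbacks under $p'$ of the forms $a$,
$\omega$ and $\im\Omega$ on $P$ are $O(\eta)$. The unscaled area form has size
$\e^2$. Hence the Gauss section is $w=(1+O(\eta\e^{-2}))\,\Omega_{p'}$, and both
$\nabla w$ and $\cos\alpha$ are $O(\eta\e^{-2})=O(\e^{N'})$.
Lemmas~\ref{lem:gauss} and~\ref{lem:jacobi} give \eqref{eq:approx} in this
region. On the discs, use \eqref{eq:discbounds} and $w=z+O(\e)$.
\end{proof}

The area of $\Sigma$ is not controlled in terms of $\e$. We therefore need to
invert $L$ in H\"older spaces, with a bound independent of the area.

\begin{lemma}\label{lem:inverse}
The Jacobi operator of $F^0$ is invertible, and the norm of
$L^{-1}:C^{1,1/2}\to C^{3,1/2}$ is at most $C\e^{-31}$.
\end{lemma}

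\begin{proof}
\step{Step 1. The $L^2$ estimate.}
Suppose that $Ls=\zeta s$ on $\Sigma$, with $\|s\|=1$ and $|\zeta|\leq\e^{10}$.
Outside the $Z$ copies of $B_{r_0}$ we have $|V|\leq m/4$. As in
\eqref{eq:mass}, one of these copies satisfies $\|s\|_{L^2(B_{r_0})}\geq c\e$.
On that disc, let $\chi$ pass from one to zero on $|r-R/2|\leq1$. By
Lemma~\ref{lem:decay},
\[
\|L(\chi s)\|\leq\e^{10}\|\chi s\|+C\e^{18}\leq2\e^{10}\|\chi s\| .
\]
This contradicts Proposition~\ref{prop:gap}. Hence $L^{-1}$ has norm at most
$\e^{-10}$ on $L^2$.

\step{Step 2. From $L^2$ to H\"older spaces.}
Let $k\in\{0,1\}$ and $b\leq10$. Consider operators $\cL_1$ and $\cL_2$ of
Laplace type with bounded coefficients, whose difference $U=\cL_2-\cL_1$ has
order zero and is $O(e^{-r/2}+\e^{N'})$. Suppose that
$\cL_1^{-1}:C^{k,1/2}\to C^{k+2,1/2}$ and $\cL_2^{-1}:L^2\to L^2$ both have norm
at most $C\e^{-b}$. We claim that $\cL_2^{-1}:C^{k,1/2}\to C^{k+2,1/2}$ has norm
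at most $C\e^{-3b-1}$.

Write $U=U'+U''$, where $U''=O(\e^{b+1})$ and $U'$ is supported in a set of area
$O(\e^{-2b-2})$. By a Neumann series, $(\cL_1+U'')^{-1}$ satisfies the same
bound as $\cL_1^{-1}$. Now use
\[
\cL_2^{-1}=(1-\cL_2^{-1}U')(\cL_1+U'')^{-1}.
\]
The operator $U'$ maps $C^0$ to $L^2$ with norm $O(\e^{-b-1})$. Local elliptic
estimates turn the resulting $L^2$ bound into a H\"older bound. This proves the
claim.

\step{Step 3. Conclusion.}
By Kato's inequality, the maximum principle and Schauder estimates,
$(\nabla^*\nabla+m)^{-1}$ has H\"older norm $O(\e^{-2})$. The operator $DD^*+m$
is at least $m$ on $L^2$. Step~2, with $U=W$, $k=0$ and $b=2$, shows that its
inverse has H\"older norm $O(\e^{-7})$. The identity
\[
(D^*D+m)^{-1}=m^{-1}\bigl(1-D^*(DD^*+m)^{-1}D\bigr)
\]
and Schauder estimates then bound $(D^*D+m)^{-1}:C^{1,1/2}\to C^{3,1/2}$ by
$C\e^{-9}$. Finally, apply Step~2 with $U=V$, $k=1$ and $b=10$.
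\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a small normal field $s$, take the mean curvature vector of
$\exp_{F^0}s$, transport it back to $F^0$, and project it to the normal bundle.
The result is $\HH-Ls+\mathcal Q(s)$, and it vanishes only if $\exp_{F^0}s$ is
minimal. By bounded geometry,
\[
\|\mathcal Q(s_1)-\mathcal Q(s_2)\|_{C^{1,1/2}}
\leq C\bigl(\|s_1\|_{C^{3,1/2}}+\|s_2\|_{C^{3,1/2}}\bigr)
\|s_1-s_2\|_{C^{3,1/2}},
\]
and $\mathcal Q(0)=0$. Since $N'>62$, Lemmas~\ref{lem:approx}
and~\ref{lem:inverse} show that $s\mapsto L^{-1}(\HH+\mathcal Q(s))$ is a
contraction on a ball of radius $C\e^{N'-31}$. Its fixed point gives a smooth
minimal immersion $F$ in the class $A$. The linearization at $F$ differs from
$-L$ by $O(\e^{N'-31})=o(\e^{31})$, so the Jacobi operator of $F$ is invertible.

The immersion $F$ is $C^1$-close to $F^0$, so $\cos\alpha>-1$ everywhere. By
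Lemma~\ref{lem:maximum}, $F$ is symplectic. Its K\"ahler angle is close to $0$
at the centers of the discs and close to $\pi/2$ outside the discs, so it is not
constant.

Let $\e_0\to0$. In the metric $\bar g$, the images are $C\e$-dense. After
rescaling, the discs converge smoothly on compact sets to the nonplanar surface
$F_0$. Hence the maximum of the unscaled second fundamental form is at least
$c/\e$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If the scalar curvature is nonnegative, then \eqref{eq:logw} holds with
$\lambda\leq0$. On a symplectic minimal surface with $w\not\equiv0$, the function
$\log|w|$ is then subharmonic, so the K\"ahler angle is constant. If the scalar
curvature is negative, apply Theorem~\ref{thm:main} to the class Poincar\'e dual
to $c_1(K)$.

For the last assertion, recall from \cite[Theorem~1.1]{HLS} that the critical
points of $L_\beta$ are the symplectic solutions of
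\[
\cos^3\alpha\,\HH=\beta\bigl(J(J\nabla\cos\alpha)^\top\bigr)^\perp .
\]
At $\beta=0$ and at a surface given by Theorem~\ref{thm:main}, the linearization
is $-\cos^3\alpha\,L$, which is invertible. The implicit function theorem gives
nearby solutions for small $\beta$, and they are smooth by ellipticity.
\end{proof}

\begin{appendices}
\section{The Gauss section and the Jacobi operator}\label{app}

We derive the identities used above. They are forms of results in
\cite{ES,W,MW}. We take $\omega=\bar g(J\cdot,\cdot)$, and normalize the metric
on $K$ so that $dz^1\wedge dz^2$ has length one in a unitary frame.

\subsection{The Gauss section}

For $w\in K$, let $N_w$ be the orthogonal complex structure with K\"ahler form
\[
\frac{(1-|w|^2)\,\omega+2\re w}{1+|w|^2}.
\]
These are all the orthogonal complex structures inducing the orientation of
$M$, except $-J$. An oriented plane with $\cos\alpha>-1$ is a complex line for
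exactly one $N_w$, and
\begin{equation}\label{eq:cos}
\cos\alpha=\frac{1-|w|^2}{1+|w|^2}.
\end{equation}
An immersion $F$ with $\cos\alpha>-1$ thus determines a section $w$ of $F^*K$,
its \emph{Gauss section}. On $\C^2$, we write $w$ as a multiple of
$\Omega=i\,dz^1\wedge dz^2$, and then $N_w=T_wJT_w^{-1}$.

\begin{lemma}\label{lem:gauss}
The mean curvature vector is the image of $\bar\partial w$ under an invertible
linear map that depends smoothly on the tangent plane. In particular, $F$ is
minimal if and only if $w$ is holomorphic.
\end{lemma}

\begin{proof}
The statement is pointwise, so normal coordinates reduce it to $\C^2$. Let $j$
be the induced complex structure. Then $dF=T_w\vartheta$ with $\vartheta$ of type
$(1,0)$. Put $\gamma=\bar\partial w\wedge\vartheta$. Since $dF$ is closed,
$T_w\,d\vartheta=-\sigma\gamma$. Therefore
\[
-\HH\,d\mu=d(dF\circ j)=T_w(i\,d\vartheta)+\sigma(i\gamma)
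=-(N_w+J)\,\sigma\gamma .
\]
The map $N_w+J=2T_wJ/(1+|w|^2)$ is invertible.
\end{proof}

\begin{lemma}\label{lem:maximum}
Let $\lambda>0$. A closed connected minimal surface with $\cos\alpha>-1$
everywhere and positive symplectic area is symplectic.
\end{lemma}

\begin{proof}
We may assume that $w\not\equiv0$. The curvature form of $K$ is $\lambda\omega$.
Hence, by Lemma~\ref{lem:gauss} and \eqref{eq:cos}, away from the zeros of $w$,
\begin{equation}\label{eq:logw}
\Delta\log|w|=-\lambda\cos\alpha=\lambda\tanh\log|w| .
\end{equation}
Thus $\log|w|$ has no positive maximum. By the strong maximum principle, either
$|w|<1$ everywhere or $|w|\equiv1$. In the second case the symplectic area is
zero.
\end{proof}

\subsection{The Jacobi operator}

Let $h$ be the second fundamental form of an immersion. Choose an oriented
orthonormal frame $e_1,\dots,e_4$ with $e_1,e_2$ an oriented tangent basis. Our
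sign convention makes $\bar R_{1212}$ a sectional curvature. The Jacobi operator
on the normal bundle $\nu$ is
\[
Ls=\nabla^*\nabla s-\sum_{i,j}\langle h_{ij},s\rangle h_{ij}
-\sum_i\bigl(\bar R(s,e_i)e_i\bigr)^\perp .
\]
The structure $N_w$ makes $\nu$ a Hermitian line bundle. We define
$D:\Gamma(\nu)\to\Gamma(T\Sigma\otimes_\C\nu)$ by
$Ds=e_1\otimes(\nabla_{e_1}s+N_w\nabla_{e_2}s)$.

\begin{lemma}\label{lem:jacobi}
Suppose that $\Ric=-\lambda\bar g$. For any immersion with $\cos\alpha>-1$,
\[
L=D^*D+\lambda-\lambda\cos^2\alpha+h*\nabla w,\qquad
DD^*=\nabla^*\nabla-\lambda\cos^2\alpha+h*\nabla w .
\]
Here $h*\nabla w$ denotes an operator of order zero that is bilinear in $h$ and
$\nabla w$, with coefficients depending smoothly on the tangent plane.
\end{lemma}

\begin{proof}
Let $k^\top$ and $k^\perp$ be the curvatures of $T\Sigma$ and $\nu$. The
Weitzenb\"ock formulas are
\[
\nabla^*\nabla=D^*D+k^\perp,\qquad DD^*=\nabla^*\nabla+k^\top+k^\perp .
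\]
We expand these by the Gauss and Ricci equations. By the Einstein condition, the
last term of $L$ is $(\lambda+\bar R_{3434})s$. The ambient curvature therefore
contributes $\lambda+\bar R_{1234}+\bar R_{3434}$ to $L-D^*D$, and
$\bar R_{1212}+\bar R_{1234}$ to $DD^*-\nabla^*\nabla$. The curvature operator
annihilates $\re w$ and sends $\omega$ to $-\lambda\omega$. It thus sends
$e^1\wedge e^2+e^3\wedge e^4$ to $-\lambda\cos\alpha\,\omega$, and
\[
\bar R_{1234}+\bar R_{3434}=\bar R_{1212}+\bar R_{1234}=-\lambda\cos^2\alpha .
\]

The remaining terms are quadratic in $h$. The tensor $\nabla w$ is linear in
$h$, and vanishes exactly when $h$ is complex bilinear for $N_w$. In that case,
$h$ contributes $-\frac12|h|^2$ to $k^\top$ and $\frac12|h|^2$ to $k^\perp$, and
$\sum\langle h_{ij},s\rangle h_{ij}=\frac12|h|^2s$. So the quadratic terms vanish
on the kernel of $h\mapsto\nabla w$, and they have the stated form.
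\end{proof}
\end{appendices}

\end{document}
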